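# Beliaev damping from the many-body Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N=\rho L^3$ bosons on a three-dimensional torus of side $L$, with pair interaction $v/\rho$. The density $\rho$ is large and $\rho^{1+\varepsilon}\le L\le\exp(\rho^c)$. We prove that a density wave created in the exact ground state decays exponentially on the time scale $t\sim\rho$, at the rate predicted by Beliaev in 1958. Consequently the dynamic structure factor has a Lorentzian line shape. No term of the $N$-body Hamiltonian is discarded, and no property of the ground state is assumed.

## 1. The result

Let $\mathbb T=(\mathbb R/L\mathbb Z)^3$, $\Omega=L^3$, $N=\rho\Omega$, and
$$H=-\sum_{j=1}^N\Delta_j+\frac1\rho\sum_{i<j}v_L(x_i-x_j),\qquad v_L(x)=\frac1\Omega\sum_{p\in(2\pi/L)\mathbb Z^3}\hat v(p)e^{ipx}.$$
Let $\Psi>0$ be the normalized ground state and $E_0$ its energy. Bogoliubov's dispersion relation and structure factor are
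$$e_p=e(|p|)=\sqrt{|p|^4+2\hat v(p)|p|^2},\qquad S_p=|p|^2/e_p .$$
We make two assumptions.

**(A)** $\hat v=\hat w^2$, where $\hat w\in C_c^\infty(\mathbb R^3)$ is real and radial and $\hat w(0)\ne0$.

**(B)** For some $k_*,c>0$ we have $e''(r)\ge cr$ on $[0,k_*]$, and $e(r)>e(k_*)$ for $r>k_*$.

Assumption (B) is the convexity that allows one phonon to split into two. It holds for small $k_*$ whenever $\hat v''(0)>-1$. It holds for any prescribed $k_*$ if $\hat v$ is replaced by $\hat v(\lambda\,\cdot)$ with $\lambda$ small.

For $K=p+q$ put $\omega=e_p+e_q-e_K$ and
$$V(p,q)=\frac{p\cdot q\,S_K+K\cdot q\,S_p+K\cdot p\,S_q-\frac12(p^2+q^2+K^2)S_pS_qS_K}{4\sqrt{S_pS_qS_K}}.\tag{1}$$
The golden-rule rate of this three-phonon vertex is
$$\gamma(|K|)=2\pi\int V(p,K-p)^2\,\delta(\omega)\,\frac{d^3p}{(2\pi)^3}.$$
For a lattice momentum $k\neq0$, let $\psi_k$ be the normalization of $\sum_je^{ikx_j}\Psi$.

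**Theorem 1.** *Assume (A) and (B). There is a continuous function $\sigma$ on $[0,k_*)$, depending only on $v$, with $\operatorname{Im}\sigma=-\gamma$ and the following property. For all $k_0<k_*$ and $\varepsilon,\tau>0$ there are $c,\rho_0>0$ such that*
$$\sup_{0\le t\le\tau\rho}\Big|\langle\psi_k,e^{-it(H-E_0)}\psi_k\rangle-e^{-it(e_k+\sigma(|k|)/\rho)}\Big|\le\rho^{-c}$$
*whenever $\rho\ge\rho_0$, $\rho^{1+\varepsilon}\le L\le\exp(\rho^c)$ and $0<|k|\le k_0$. Moreover $\gamma>0$ on $(0,k_*)$, and*
$$\gamma(k)=\frac{3k^5}{320\pi}\big(1+O(k^2)\big)\qquad(k\to0).$$

Our particles have mass $m=\frac12$, so $\gamma/\rho$ reproduces Beliaev's rate $3k^5/(640\pi m\rho)$ [2]. The function $\sigma$ is defined in (17).

The spectral measure of $H-E_0$ in $\psi_k$ is the normalized dynamic structure factor. By Lévy's continuity theorem, after centring at $e_k$ and magnifying by $\rho$, it converges to the Lorentzian with centre $\operatorname{Re}\sigma$ and half-width $\gamma$.

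### Previous results

- Dereziński, Li and Napiórkowski [6] pass heuristically from $H$ to a Friedrichs Hamiltonian and compute its golden-rule rate. Dereziński and Pettinari [8] compute the perturbative damping at positive temperature and the perturbative energy shift.
- Al-Qaiwani and Petrat [1] prove exponential decay for Friedrichs Hamiltonians with dense discrete spectrum, and name Beliaev damping as a motivation. Our condition $L\ge\rho^{1+\varepsilon}$ corresponds to their condition $\beta<\frac12$.
- For $H$ itself, Seiringer [16] proved Bogoliubov's excitation spectrum at fixed volume, and [4] expands it to all orders. Dereziński and Napiórkowski [7] allow growing volumes, but need at least $L^5\lesssim\rho$.
- Large-volume dynamics has been controlled for fixed times, at the Bogoliubov level in [15] and at the Hartree level, in the thermodynamic limit, in [9]. Chen and Hott [5] obtain Boltzmann collision terms on times far shorter than the kinetic time.
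- Kinetic-time results for other models include [13]. The recently announced proofs of condensation and depletion in the dilute gas [14] concern static properties.

To my knowledge, Theorem 1 is the first proof of Beliaev damping for a many-body Hamiltonian. It does not cover the dilute limit with a fixed potential, or the limit $L\to\infty$ at fixed $\rho$.

### Plan and conventions

Sections 2 and 3 determine $\nabla\log\Psi$ beyond all powers of $1/\rho$, in the collective variables of Bogoliubov and Zubarev [3]. Section 4 bounds the density cumulants by a Helffer–Sjöstrand recursion [10]. Section 5 uses non-Gaussian Wick polynomials, as in [12], to intertwine $H$ with a three-phonon Hamiltonian.

The decay products decay on the same time scale as the original phonon, so a Friedrichs truncation does not approximate the state. Sections 6 and 7 control the whole cascade, using Kato smoothness [11] and dispersion.

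Put $\mu=\rho^{-1/2}$ and $\ell=\lceil\log L\rceil$. We prove an error bound $O(\rho^{-c_0})$, with fixed $c_0>0$, along every sequence with
$$\rho\to\infty,\qquad L\ge\rho^{1+\varepsilon},\qquad \ell=\rho^{o(1)}.$$
This suffices, because counterexamples with $c=1/j$ and $\rho\ge j$ would form such a sequence.

The letter $\Theta$ denotes a quantity bounded by $\ell^C$, where $C$ is independent of all orders and degrees. It may change from line to line. We write $A\preceq B$ for $A\le\rho^{o(1)}B$.

For lattice momenta, $\int_p=\Omega^{-1}\sum_{p\ne0}$ and $\delta(p)=\Omega\mathbf 1_{p=0}$. Terms containing a zero mode are omitted. Functions of $p$ also denote Fourier multipliers and their kernels.

## 2. Polynomials in the density

Define
$$\xi=\mu\Big(\sum_j\delta_{x_j}-\rho\Big),\qquad \nu=1+\mu\xi\ge0,\qquad X_p=\int e^{ipx}\xi .$$
After subtracting a constant, $H=-\Delta+\frac12\langle\xi,\hat v\xi\rangle$.

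A *polynomial of momentum $P$* is a finite sum
$$F=\sum_n\int f_n\,\xi^{\otimes n}=\sum_n\int_{p_1,\dots,p_n}\delta\Big(\sum p_i-P\Big)\hat f_n\,X_{p_1}\cdots X_{p_n},$$
where the $f_n$ are symmetric trigonometric polynomials with all $p_i\neq0$. It can be evaluated at any mean-zero distribution $\xi$. Its *size* is the largest value of $\sum_i(1+|p_i|)$ among its monomials.

Write $F'(x)$ and $F''(x,y)$ for functional derivatives, and put $TF(x)=\nabla_x\cdot\nabla_yF''(x,y)|_{y=x}$. On configuration space the chain rule gives
$$\nabla F\cdot\nabla G=\Gamma(F,G):=(\Gamma_0+\mu\Gamma_1)(F,G),\qquad \Delta F=\langle\xi,\Delta F'\rangle+T_0F+\mu T_1F,$$
where, for $a=0,1$,
$$\Gamma_a(F,G)=\int\xi^a\,\nabla F'\cdot\nabla G',\qquad T_aF=\int\xi^a\,TF .$$
Let $\mathcal D$ multiply each monomial by $\sum e_{p_i}$, and let $\mathcal D^{-1}$ be its inverse, set to zero on constants. Size is subadditive under $\Gamma_a$, and is not increased by $T_a$ or $\mathcal D^{-1}$.

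Let $P_t=e^{-te}\mathbf 1_{p\ne0}$. Its dyadic piece at $|p|\sim\lambda$ has a kernel of $L^1$ norm at most $Ce^{-ct(\lambda+\lambda^2)}$. Only $\lambda\gtrsim1/L$ occur, so
$$\|e^{-1}\nabla\|_1\le\int_0^\infty\|\nabla P_t\|_1\,dt\le C\ell.\tag2$$
Likewise, a symbol of order zero supported in $|p|\le\ell^C$ has a kernel of $L^1$ norm $O(\ell)$. Define
$$[f]=\Omega^{-1}\sup_{t_1,\dots,t_n\ge0}\|P_{t_1}\otimes\dots\otimes P_{t_n}f\|_{L^1(\mathbb T^n)},$$
$$\|F\|_r=\sum_{n\ge0}r^{n-2}[f_n],\qquad \|F\|_r'=\sum_{n\ge1}r^{n-2}[\nabla_1f_n].$$
Then $|\hat f_n|\le[f_n]$. By translation covariance, $\Omega^{-1}\|f_n\|_1$ is the $L^1$ norm of $f_n$ with any one variable frozen. Let $\Pi$ be a smooth frequency cutoff equal to one on $|p|\le\ell^{14}$.

**Lemma 2.** *There is $\vartheta=\ell^C$ such that, for polynomials of size at most $\ell^{14}$ and all $r\ge1$,*
$$\|\mathcal D^{-1}F\|_r'\le\vartheta\|F\|_r,\quad \|\Gamma_a(F,G)\|_r\le\vartheta r^a\|F\|'_r\|G\|'_r,\quad \|T_aF\|_r\le\vartheta r^{a-2}\|F\|'_r .$$
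*If $\|\Pi\xi\|_\infty\le r$, then $|F(\xi)|\le\Omega r^2\|F\|_r$ and $\|\nabla F'\|_\infty\le\vartheta r\|F\|'_r$. In that case $\nabla_xF''(x,y)$ also has $L^1$ norm at most $\vartheta\|F\|_r'$ in each variable.*

*Proof.* The kernel of $\mathcal D^{-1}F$ is $\int_0^\infty P_t^{\otimes n}f_n\,dt$. Apply (2) in the first variable. The supremum in $[\,\cdot\,]$ absorbs the other factors $P_t$.

For $\Gamma_a$, freeze the common variable of the two kernels and integrate over the others. For $T_a$, use Bernstein's inequality $\|\nabla h\|_\infty\le\Theta\|h\|_1$ in the second variable. The degrees cost a factor $\Theta$, as does the semigroup on the new variable when $a=1$. The remaining bounds follow from Hölder's inequality. ∎

For a real polynomial $U$, define the local energy
$$E_U=e^UHe^{-U}=\Delta U-\Gamma(U,U)+\tfrac12\langle\xi,\hat v\xi\rangle .$$
Put $u=(S^{-1}-1)/2$ and $U_0=\frac12\langle\xi,u\xi\rangle$. Since $\hat v=2p^2u(1+u)$, the terms of order $\mu^0$ in $E_{U_0}$ add up to a constant. For $j\ge1$, define $U_j$ by solving, modulo constants,
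$$(\mathcal D-T_0)U_j=T_1U_{j-1}-\sum_{i=1}^{j-1}\Gamma_0(U_i,U_{j-i})-\sum_{i=0}^{j-1}\Gamma_1(U_i,U_{j-1-i}).\tag3$$
By induction, $U_j$ has momentum zero, degree at most $j+2$, and size at most $Cj$. Set
$$M=\ell^{13},\qquad U^{[m]}=\sum_{j\le m}\mu^jU_j,\qquad U=U^{[M]}.$$

**Lemma 3.** *For $r\ge2\vartheta$ and $1\le j\le M$ we have $\|U_j\|'_r\le(\Theta r)^j$, with $\Theta$ independent of $r$. There is a constant $E_*$ such that, for any fixed power $r_0$ of $\ell$,*
$$|E_U(\xi)-E_*|\le e^{-M}\quad\text{if }\|\Pi\xi\|_\infty\le r_0.\tag4$$

*Proof.* The symbol $pu_p$ has order zero and compact support, so we may assume $\|U_0\|'_r\le\vartheta$. Since $\|T_0\mathcal D^{-1}\|\le\frac14$, the numbers $a_j=r^{-j}\|U_j\|_r'$ satisfy
$$a_j\le2\vartheta^2\Big(a_{j-1}+\sum_{i=1}^{j-1}a_ia_{j-i}+\sum_{i=0}^{j-1}a_ia_{j-1-i}\Big).$$
Induction gives $a_j\le(10M\vartheta^4)^{2j-1}$. By (3), every nonconstant term of $E_U$ has order greater than $M$ in $\mu$. Their sum is at most $\Omega\Theta(\mu\Theta)^{M+1}\le e^{-M}$. ∎

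## 3. The exact ground state

Let $\mathbb P=\Psi^2dx$, with expectation $\mathbb E$. On $L^2(\mathbb P)$, the operator $H-E_0$ becomes $\mathcal L=-\Delta-2\nabla\log\Psi\cdot\nabla$, and
$$\mathbb E[(\mathcal LF)G]=\mathbb E\,\Gamma(F,G).$$
We compare it with $\mathcal L_m=-\Delta+2\Gamma(U^{[m]},\cdot)$, which maps polynomials to polynomials.

**Proposition 4.** *There is $r_0=\ell^C$ such that, for $r_0\le r\le\rho$, $1\le m\le\ell^4$, and $F$ of size at most $\ell^{11}$,*
$$\|F\|_{L^2(\mathbb P)}\le2\Omega r^2\|F\|_r,\qquad \|(\mathcal L-\mathcal L_m)F\|_{L^2(\mathbb P)}\le L^C\mu^{m/2}\|F\|'_r .$$

The proof uses matching lower and upper bounds on $E_0$. Put $R=M^3$ and $\mathcal K=(1-\Delta)^{-3}$. The kernel of $\mathcal K$ is positive and $C^2$, and its derivatives of order at most five are integrable. With $\|f\|_q^+=\|\mathcal K^{-1}f\|_q$, Leibniz's rule therefore gives
$$\|fh\|_q^+\le C\|f\|_q^+\|h\|_\infty^+,\qquad q=1,\infty.\tag5$$
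Choose $r_0\ge2\vartheta$ so that $\|\mathcal K\xi\|_\infty\le\ell^2R$ implies $\|\Pi\xi\|_\infty\le r_0/2$.

### Step 1: a lower bound that penalizes large fields

Given a vector field $y(x;\xi)$, put $Y_j=\mu y(x_j;\xi)$ and $t_y(x)=\nabla_z\cdot\frac{\delta y(x)}{\delta\xi(z)}\big|_{z=x}$. If $Y$ is $C^1$, integration by parts gives
$$E_0=\mathbb E|\nabla\log\Psi+Y|^2+\mathbb E\,\mathcal E,\qquad \mathcal E=\langle\xi,\operatorname{div}y\rangle+\int\nu\,(t_y-|y|^2)+\tfrac12\langle\xi,\hat v\xi\rangle.\tag6$$
We choose a bounded $y$ that equals $\nabla U'$ for small fields. It need not be a gradient.

Take a smooth increasing $g$ with $g=0$ on $[0,1]$, $g=1$ on $[2,\infty)$, and $g(t)=e^{-1/(t-1)}$ just above $1$. Then $g'\le C(M^2g+e^{-3M})$. For $z\in\mathbb R^3$ put
$$\theta_1(z)=g(|z|/R)\,z,\qquad\theta_2(z)=g(|z|/R)\,z/|z| .$$
By (A), $\mathfrak m=\hat w\,|p|/\sqrt{e(e+p^2)}$ is a compactly supported symbol of order zero. It satisfies $\mathfrak m^2=uS=(1-S)/2\le\frac12$. Define
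$$\zeta=\nabla S^{-1}\xi,\qquad z_1=\mathfrak m\zeta,\qquad z_2=\mathcal K\zeta,\qquad s=\mathfrak m\theta_1(z_1)+\mathcal K\theta_2(z_2).$$
With $g_i=g(|z_i|/R)$, the penalty is
$$\mathcal B=\langle\zeta,s\rangle=\int\big(g_1|z_1|^2+g_2|z_2|\big).$$
Note that $\mathcal K\xi=-e^{-1}\operatorname{div}z_2$. Split $\xi=\tilde\xi+\eta$, where $\mathcal K\eta=-e^{-1}\operatorname{div}\theta_1(z_2)$. By (2),
$$\|\mathcal K\tilde\xi\|_\infty\le C\ell R,\qquad\|\mathcal K\eta\|_1\le C\ell\mathcal B.\tag7$$
Now take $y=y_0+y_1$, where
$$y_0=\nabla u\xi-s=\mathfrak m\big((1-g_1)z_1\big)-\mathcal K\theta_2(z_2),\qquad y_1=\nabla(U-U_0)'(\tilde\xi).$$
Also put $\tilde t=T(U-U_0)(\tilde\xi)$. Lemmas 2 and 3 and Bernstein's inequality give
$$\|y_0\|_\infty^+\le\Theta,\qquad\|y_1\|^+_\infty+\|\operatorname{div}y_1\|^+_\infty+\|\tilde t\|^+_\infty\le\mu\Theta,\qquad\|y_0-\nabla u\tilde\xi\|_1^+\le\Theta\mathcal B.\tag8$$
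Expanding the expression in (6),
$$\mathcal E=T_0U_0+\mathcal B-\|s\|_2^2+\int\nu\,(t_{y_1}-\tilde t-t_s)+\mathcal Q(\xi,y_0),$$
where
$$\mathcal Q(\xi,y_0)=\big\langle\xi,\operatorname{div}y_1+\mu\tilde t-\mu|y_0+y_1|^2\big\rangle+\int\big(\tilde t-2y_0\cdot y_1-|y_1|^2\big).$$
We estimate the last three terms of $\mathcal E$.

First, $\mathfrak m^2\le\frac12$ gives
$$\|s\|_2^2\le\tfrac32\|\mathfrak m\theta_1(z_1)\|_2^2+3\|\theta_2(z_2)\|_2^2\le(\tfrac34+3/R)\,\mathcal B .$$

Second, let $h=|D\theta_1(z_1)|+|D\theta_1(z_2)|+|D\theta_2(z_2)|$. Then $h\le C$ and $\|h\|_1\le C\mathcal B/M+e^{-2M}$. Each of $t_s$ and $t_{y_1}-\tilde t$ is a sum of terms
$$\int(\mathcal Kj)(x,x')\,D\theta_i(z_l(x'))\,n_l(x'-x)\,dx'.$$
Here $n_l$ is the kernel of $\mathfrak m\nabla\nabla S^{-1}$ or of $\mathcal K\nabla\nabla S^{-1}$, and is bounded. The kernel $j$ has total variation at most $C\ell$ in each variable. Indeed, for $t_s$ it is $\mathcal K^{-1}\mathfrak m$ or the identity, and for $t_{y_1}-\tilde t$ Lemma 2 bounds it by $\mu\Theta$.

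Hence $|t_s|+|t_{y_1}-\tilde t|\le\mathcal Kf$, where $f\ge0$ and $\|f\|_q\le C\ell\|h\|_q$ for $q=1,\infty$. Because $\nu\ge0$, the trace term is bounded in modulus by
$$\int(1+\mu\mathcal K\tilde\xi+\mu\mathcal K\eta)f\le o(1)\mathcal B+e^{-M}.$$

Third, (5), (7) and (8) show that
$$|\mathcal Q(\xi,y_0)-\mathcal Q(\tilde\xi,y_0)|+|\mathcal Q(\tilde\xi,y_0)-\mathcal Q(\tilde\xi,\nabla u\tilde\xi)|\le\mu\Theta\mathcal B .$$
Moreover $T_0U_0+\mathcal Q(\tilde\xi,\nabla u\tilde\xi)=E_U(\tilde\xi)$. By (4), every configuration therefore satisfies
$$\mathcal E\ge E_*+\mathcal B/5-2e^{-M}.\tag9$$

### Step 2: the upper bound

Run the diffusion $dx=-2\nabla U\,dt+\sqrt2\,dB$ on $\mathbb T^N$, starting from independent uniform points. Let $t_*$ be the first time at which $\|\mathcal K\xi_t\|_\infty\ge R$. We claim that $t_*>e^M$ with probability $1-o(1)$.

Fix $(t,x)$ and put $f_s=(P_{t-s}\mathcal K)(x-\cdot)$. On $\{t\le t_*\}$, Itô's formula gives
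$$\mathcal K\xi_t(x)=\langle\xi_0,f_0\rangle-2\int_0^t\big\langle\nabla(U-U_0)'+\mu\xi_s\nabla U',\nabla f_s\big\rangle\,ds+\mathcal M_t ,$$
where $\mathcal M$ is a continuous martingale stopped at $t_*$.

The first term is a sum of independent centred variables of size $O(\mu)$, with total variance $O(1)$. The integral is $O(\mu\Theta)$ by (2) and (5). Since $|\nabla f_s|^2\le C\,\mathcal K*|\nabla P_{t-s}|$ and $\mathcal K\nu_s\le2$, the quadratic variation of $\mathcal M$ is at most $C\ell$. So the right side exceeds $R/2$ in modulus with probability at most $Ce^{-cR^2/\ell}$.

Take a union bound over a grid of mesh $L^{-20}$ in $[0,e^M]\times\mathbb T$. With probability $1-o(1)$, it also holds that no Brownian motion moves more than $L^{-9}$ between consecutive grid times. The drift is bounded before $t_*$. The field $\mathcal K\xi(x)$ is $CN$-Lipschitz in $x$ and in the particle positions, and $N\le L^4$. The claim follows.

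Now let $h=\Psi e^U$. The process
$$\frac{h(x_t)}{h(x_0)}\exp\int_0^t(E_0-E_U)\,ds$$
is a martingale of mean one. The Feynman–Kac formula at time $L^2$ gives $\operatorname{osc}\log\Psi\le L^C$, and $|U|\le L^C$ before $t_*$. Take $t=e^M$, restrict to $\{t_*>e^M\}$, and use (4). This yields
$$E_0\le E_*+L^Ce^{-M}.\tag{10}$$

### Step 3: proof of Proposition 4

By (6), (9) and (10),
$$\mathbb E|\nabla\log\Psi+Y|^2+\mathbb E\mathcal B\le e^{-M/2}.$$
On $\{\mathcal B\le e^{-M/4}\}$, (7) gives $\|\Pi\xi\|_\infty\le r_0$. On this event Lemmas 2 and 3 give
$$|Y-\nabla U^{[m]}|\le L^C\big(\mathcal B+(\mu\Theta)^{m+1}\big),\qquad|\nabla F|\le L^C\|F\|_r',\qquad|F|\le\Omega r^2\|F\|_r .$$
The complementary event has probability at most $e^{-M/4}$. There we use the deterministic bound $\|\Pi\xi\|_\infty\le L^C$, which loses at most a factor $L^{C\ell^{11}}=e^{o(M)}$.

Since $\mathcal L-\mathcal L_m=-2(\nabla\log\Psi+\nabla U^{[m]})\cdot\nabla$, both estimates follow. ∎

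## 4. Cumulants

Let $\kappa$ denote joint cumulants under $\mathbb P$.

**Proposition 5.** *For $1\le n\le4\ell^2$ and nonzero momenta of modulus at most $\ell^3$,*
$$|\kappa(X_{p_0},\dots,X_{p_n})|\le\delta\Big(\sum p_i\Big)\,\Theta^n\mu^{n-1}\prod_{i=1}^n|p_i|,\qquad\mathbb E|X_p|^2=\Omega S_p\big(1+O(\mu\Theta)\big).$$

*Proof.* Take $m=\ell^4$ and write $\mathcal L_m=\mathcal D+\mathcal R$, where
$$\mathcal R=-T_0-\mu T_1+2\mu\Gamma_1(U_0,\cdot)+2\Gamma(U^{[m]}-U_0,\cdot).$$
Let $r_0\le r\le r_1:=\mu^{-1}\ell^{-C}$ with $C$ large, enlarging $r_0$ if necessary. By Lemmas 2 and 3, $\mathcal R\mathcal D^{-1}$ has norm at most $\Theta(r^{-2}+\mu r)\le e^{-1}$ for $\|\cdot\|_r$.

Put $\mathcal G=\mathcal D^{-1}\sum_{j<m}(-\mathcal R\mathcal D^{-1})^j$. This operator raises size by at most $Cm^2$. By Proposition 4,
$$A=\text{const}+\mathcal L\mathcal GA+O_{L^2(\mathbb P)}\big(L^Ce^{-m}\|A\|_r\big).$$
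Divide the identity $\mathbb E[(\mathcal LF)e^Z]=\mathbb E[\Gamma(F,Z)e^Z]$ by $\mathbb Ee^Z$, and take multilinear coefficients in $Z=\sum t_iX_{p_i}$. With $\mathcal C_pA=\Gamma(\mathcal GA,X_p)$ we obtain
$$\kappa(A,X_{p_1},\dots,X_{p_n})=\sum_i\kappa\big(\mathcal C_{p_i}A,(X_{p_j})_{j\ne i}\big)+O\big(L^{Cn}e^{-m}\|A\|_r\big).\tag{11}$$
The error bound uses only $|X_p|\le N$. Lemma 2 gives
$$\|\mathcal C_pA\|_r\le\Theta|p|r^{-1}\|A\|_r .$$

Iterate (11), starting from $A=X_{p_0}$, which has norm $r^{-1}$. All sizes stay below $C\ell^{10}$. By Proposition 4, the $n!$ resulting expectations sum to at most $\Omega\Theta^nr^{1-n}\prod_{i\ge1}|p_i|$.

Choose $r=r_1$. The accumulated error is at most $e^{C\ell^3-\ell^4}$, which is smaller than this bound because $|p_i|\ge1/L$. Translation invariance supplies the factor $\delta$.

For the second assertion, use $\mathbb E[X_{-p}\mathcal LX_p]=\Omega p^2$ and $\|\mathcal RX_p\|_{r_0}\le\mu\Theta|p|$. One application of (11) gives $|\kappa(\mathcal RX_p,X_{-p})|\le\Omega\mu\Theta p^2$. Hence $e_p\mathbb E|X_p|^2=\Omega p^2(1+O(\mu\Theta))$. ∎

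Put $\tilde X_p=X_p/\sqrt{S_p}$. Since $S_p\ge c\min(1,|p|)$, choosing $p_0$ to be the largest momentum shows that
$$|\kappa(\tilde X_{p_1},\dots,\tilde X_{p_b})|\le\delta\Big(\sum p_i\Big)\Theta^b\mu^{b-2}.\tag{12}$$

## 5. Reduction to a three-phonon Hamiltonian

Consider the Fock space with $[a_p,a_q^*]=\delta(p-q)$, number operator $\mathcal N$, and $H_0=d\Gamma(e)$. Put
$$D=\Big\lfloor\frac{\log\rho}{\sqrt{\log\log\rho}}\Big\rfloor,\qquad d=\frac1{\log\rho}.$$
Then $C^D=\rho^{o(1)}$, $D^{-D}=O(\rho^{-\infty})$, and $Dd\to0$. A *test vector* has at most $D+10$ particles, with momenta bounded by a fixed constant.

A *vertex of type $(i,j)$*, where $i,j\ge1$, is an operator
$$\int\delta\Big(\sum p-\sum q\Big)\,w\;a^*_{p_1}\cdots a^*_{p_i}a_{q_1}\cdots a_{q_j}.$$
When momenta and particle numbers are at most $\Theta$, Schur's test bounds its norm by $\Theta^{i+j}\sup|w|$. A *remainder* is a bounded number of vertices with $3\le i+j\le4$, each with $|w|\preceq1$ and bounded outgoing momenta on test vectors.

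### The embedding

Define Wick products $\langle\!\langle A_1,\dots,A_n\rangle\!\rangle$ as the multilinear coefficients of $e^Z/\mathbb Ee^Z$, where $Z=\sum t_iA_i$. Set
$$J\,a^*_{p_1}\cdots a^*_{p_n}|0\rangle=\langle\!\langle\tilde X_{p_1},\dots,\tilde X_{p_n}\rangle\!\rangle .$$
Expand $\mathbb Ee^{Z+Z'}/(\mathbb Ee^Z\,\mathbb Ee^{Z'})$. This expresses the inner product of two Wick products as a sum of products of cumulants, over partitions in which every block meets both factors.

By Proposition 5, (12) and Schur's test, a pair block is an operator of norm $1+O(\mu\Theta)$. A block with $b\ge3$ legs has norm at most $(\Theta\mu^{1/3})^b$. In the $n$-particle sector, at most $n!\,(4n^3)^l$ partitions have $l$ legs on each side outside pair blocks. Summing over $l$, and then over sectors, gives
$$\|J\|\le\Theta\quad\text{on vectors with }\mathcal N\le2\ell^2\text{ and momenta at most }\ell^3.\tag{13}$$

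For $K=p+q$ define
$$\mathfrak g=\frac{p\cdot q\,S_K-K\cdot q\,S_p-K\cdot p\,S_q-\frac12(p^2+q^2+K^2)S_pS_qS_K}{e_p+e_q+e_K},\qquad V_\pm=V\mp\frac{\omega\,\mathfrak g}{4\sqrt{S_pS_qS_K}} .$$
For bounded momenta,
$$V^2\le C|p||q||K|,\qquad \mathfrak g^2/(S_pS_qS_K)\le C|K|.\tag{14}$$

Call a real rotation-invariant function $s(p,K)$ *regular* if, for bounded $K$, it has bounded support in $p$ and satisfies
$$|s|\le C|K|,\qquad|\nabla s|\le C\min(|p|,|K|,|p\pm K|)^{-C}.$$

**Proposition 6.** *On test vectors,*
$$\big\|\mathcal LJ-J\big(H_0+\mu A+\mu^2d\Gamma(\sigma_1^L)+\mu^2W\big)\big\|\preceq\mu^3 .$$
*Here $W$ is a remainder, $\sigma_1^L(K)=\int_ps_1(p,K)$ for a regular $s_1$ depending only on $v$, and*
$$A=\int_{p,q}\big(V_+\,a_p^*a_q^*a_{p+q}+V_-\,a^*_{p+q}a_pa_q\big).$$

*Proof.* The generating function gives two identities:
$$\mathcal L\langle\!\langle A_1,\dots,A_n\rangle\!\rangle=\sum_i\langle\!\langle\mathcal LA_i,(A_l)_{l\ne i}\rangle\!\rangle-2\sum_{i<j}\langle\!\langle\Gamma(A_i,A_j),(A_l)_{l\ne i,j}\rangle\!\rangle,$$
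$$\Big\langle\!\Big\langle\prod_iB_i,A_{\mathcal J}\Big\rangle\!\Big\rangle=\sum_{I\ne\emptyset}\ \sum_{\mathcal J'\subset\mathcal J}\kappa\Big(\prod_{i\notin I}B_i,A_{\mathcal J'}\Big)\langle\!\langle B_I,A_{\mathcal J\setminus\mathcal J'}\rangle\!\rangle .$$
The second follows by expanding $\prod B_i$ in Wick products for the tilted measure. The cumulant in it is a sum over partitions in which every block contains some $B_i$.

A Wick product with a constant argument vanishes. Also $\Gamma(X_p,X_q)=-p\cdot q\,(\delta(p+q)+\mu X_{p+q})$.

*Higher orders.* Replace $\mathcal LX_K$ by $\mathcal L_mX_K$ with $m=\ell^2$. By Proposition 4 the total error is $L^{CD}\mu^{m/2}=O(\rho^{-\infty})$. We have
$$\mathcal L_mX_K=e_KX_K+\sum_{j=1}^{m+1}\mu^jQ_j,\qquad Q_j=2\mathbf 1_{j\le m}\Gamma_0(U_j,X_K)+2\Gamma_1(U_{j-1},X_K).$$
The polynomial $Q_j$ has degree at most $j+1$, size $O(j)$, and Fourier coefficients at most $\Theta^j|K|$. The factor $|K|$ compensates for the normalization $S_K^{-1/2}$.

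Apply the second identity. Since $I\ne\emptyset$, every resulting term is a vertex. Each cumulant block contains an integrated momentum, which absorbs its $\delta$.

A term from $Q_j$ with blocks of sizes $b_i$ has order $o=j+\sum(b_i-2)$ in $\mu$. Its blocks contain at most $2o$ legs in total. By (12) and (13), all terms of order $o$ together have norm at most $(\mu\Theta)^o$. The orders $o\ge3$ thus give the stated error.

*Order one.* By (3), $U_1=\frac13\int\delta(p_1+p_2+p_3)\,u_3\,X_{p_1}X_{p_2}X_{p_3}$, where
$$u_3=\frac{\sum_{i<j}p_i\cdot p_j\,u_{p_i}u_{p_j}}{e_{p_1}+e_{p_2}+e_{p_3}} .$$
So $Q_1=\int_pb(p,q)X_pX_q$, with $q=K-p$ and
$$b(p,q)=K\cdot(pu_p+qu_q)+2K^2u_3(p,q,-K)=\frac{K\cdot q\,S_p+K\cdot p\,S_q+e_K\mathfrak g}{2S_pS_q}.$$
The splitting kernel is therefore $b\sqrt{S_pS_q/S_K}=V_+$. The merging kernel comes from $\Gamma$ and from one pair contraction. It equals
$$\big(p\cdot q+S_q\,b(-q,K)+S_p\,b(-p,K)\big)\sqrt{\frac{S_K}{S_pS_q}}=\frac{K\cdot q\,S_p+K\cdot p\,S_q+(e_p+e_q)\mathfrak g}{2\sqrt{S_pS_qS_K}}=V_- .$$
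Here we used that $\mathfrak g$ is even and symmetric in $(p,q,-K)$. The relative error $O(\mu\Theta)$ in the pair cumulant is put into $W$.

*Order two.* All terms except those of type $(1,1)$ go into $W$. The $(1,1)$ coefficient is the linear coefficient of $Q_2$, plus $3\int_pS_p\hat Q_2(K,p,-p)$. The quartic and quadratic parts of $U_2$ are
$$U_2^{(4)}=-\mathcal D^{-1}\big(\Gamma_0(U_1,U_1)+2\Gamma_1(U_0,U_1)\big),\qquad U_2^{(2)}=\mathcal D^{-1}\big(T_0U_2^{(4)}+T_1U_1\big).$$
These formulas show that the coefficients of $U_0,U_1,U_2$ are compactly supported and $O(1/\sum|p_i|)$.

They also exhibit the $(1,1)$ coefficient as a single sum $\int_ps_1(p,K)$, up to $O(\Omega^{-1})$ from $p=\pm K$. The function $s_1$ is $O(|K|)$. It is a rational expression in scalar products and in the values of $e$ at $p$, $K$ and $p\pm K$, with denominators vanishing only when one of these momenta does. Thus $s_1$ is regular. ∎

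### Removing the nonresonant terms

Fix $k_1\in(k_0,k_*)$. For $q=K-p$ use bipolar coordinates
$$|p|=\tfrac12(y+|K|z),\qquad|q|=\tfrac12(y-|K|z),\qquad y\ge|K|,\quad|z|\le1 .$$
After integration over the azimuth, $d^3p=\pi|p||q|\,dy\,dz$. Since $e'\ge c$ on a neighbourhood of $[0,k_*]$, comparison with lattice cells gives
$$\int_p\mathbf 1\{|p|,|K-p|\le k_*,\ e_p+e_{K-p}\in I\}\le C|I|\qquad\text{for intervals with }|I|\ge1/L.\tag{15}$$

Let $\chi\in C_c^\infty(-1,1)$ be real and equal to one near zero. Define
$$\beta=V\chi(\omega/d),\qquad B_+=\int_{p,q}\beta\,a_p^*a_q^*a_{p+q},\qquad B_-=B_+^*,\qquad B=B_++B_-,$$
$$s_2=\frac{2(\beta^2-V_+V_-)}\omega,\qquad\sigma_2^L=\int_p(s_1+s_2),\qquad H_{\rm eff}=H_0+\mu B+\mu^2d\Gamma(\sigma_2^L).$$

**Proposition 7.** *There is an operator $\mathcal T$ with $\|\mathcal T-1\|\preceq\mu$ on test vectors, such that*
$$\|\mathcal LJ\mathcal T-J\mathcal TH_{\rm eff}\|\preceq\mu^{7/3}\quad\text{on }\{\mathcal N\le D,\ H_0\le e(k_1)\}.$$

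*Proof.* Let $G$ be the sum of the splitting vertex with kernel $(\beta-V_+)/\omega$ and the merging vertex with kernel $(V_--\beta)/\omega$. By (14) both kernels are $O(1/d)$, and $[H_0,G]=B-A$.

Up to an error $\preceq\mu^3$, the operator $1+\mu G+\frac12\mu^2G^2$ intertwines the Fock space operator of Proposition 6 with
$$H_0+\mu B+\mu^2\big(d\Gamma(\sigma_1^L)+W+\tfrac12[A+B,G]\big).$$
The double contractions in the commutator term give $d\Gamma(\int_ps_2)$. The single contractions form a remainder. So this operator equals $H_{\rm eff}+\mu^2W'$ with $W'$ a remainder.

Split each vertex of $W'$ according to whether its energy transfer exceeds $\mu^{2/3}$ in modulus. The part with large transfer equals $-[H_0,G_2]$, where $\|G_2\|\preceq\mu^{-2/3}$.

On the stated subspace, the other part involves only momenta below $k_*$. Each of its vertices has at least two legs on one side, so (15) and Schur's test bound it by $\preceq\mu^{1/3}$. Take $\mathcal T=(1+\mu G+\frac12\mu^2G^2)(1+\mu^2G_2)$. ∎

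## 6. Dispersion and the self-energy

**Lemma 8.** *(a) Suppose $a$ is supported in $|p|\le k_*$ and $|\partial^\alpha a|\le|p|^{-|\alpha|}$ for $|\alpha|\le4$. Then for $0\le s\le\tau\rho$,*
$$\sup_x\Big|\int_pa(p)e^{ipx-ise_p}\Big|\le C(1+s)^{-3/2}.$$
*(b) Suppose $0<|K|\le k_*$, and $a$ is smooth and supported in $[0,k_*)^2$. Then for all $s\ge0$,*
$$\Big|\int V(p,K-p)^2\,a(|p|,|K-p|)\,e^{-is\omega}d^3p\Big|\le C\|a\|_{C^3}(1+s)^{-4/3}.$$

*Proof.* We may assume $s\ge1$.

(a) Each dyadic piece of $a$ has a kernel of bounded $L^1$ norm. It therefore suffices to treat a radial bump $\phi_\lambda$ at $|p|\sim\lambda$. On $\mathbb R^3$ the kernel is a constant times
$$|x|^{-1}\int\phi_\lambda(r)\,r\sin(r|x|)\,e^{-ise(r)}dr .$$
For $|x|\sim s$, van der Corput's lemma and (B) bound it by $C\lambda^{1/2}s^{-3/2}$. Elsewhere, nonstationary phase gives $C\lambda^3(1+\lambda s+\lambda|x|)^{-4}$.

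Since $s\ll L$ and $\lambda\gtrsim1/L$, the periodized kernel is also $O(\lambda^{1/2}s^{-3/2})$. Sum over $\lambda$.

(b) The numerator in (1) is a smooth function of the three lengths, and vanishes when $|K|=0$ and $|p|=|q|$. Thus $|p||q|V^2$ is $|K|$ times a smooth function of $(y,z,|K|)$.

Integrate by parts twice in $y$, using $\partial_y\omega\ge c$. Up to $O(s^{-2})$, what remains is $|K|/s$ times an oscillatory integral over $z$ at $y=|K|$. There $\partial_z^2\omega\ge c|K|^3$ by (B). Van der Corput's lemma gives the bound
$$C|K|s^{-1}\min\{1,(s|K|^3)^{-1/2}\}\le Cs^{-4/3}.\qquad∎$$

For $|K|\le k_1$ define
$$c_K(s)=\int\beta^2e^{-is\omega}\frac{d^3p}{(2\pi)^3},\qquad\sigma_{\rm res}(K)=-2i\int_0^\infty c_K(s)\,ds,\tag{16}$$
and
$$\sigma(|K|)=\int(s_1+s_2)\frac{d^3p}{(2\pi)^3}+\sigma_{\rm res}(K)=\int\Big(s_1-\frac{2V_+V_-}{\omega-i0}\Big)\frac{d^3p}{(2\pi)^3}.\tag{17}$$
The last expression shows that $\sigma$ does not depend on $d$. Since $V_\pm=V$ when $\omega=0$, it also shows that $\operatorname{Im}\sigma=-\gamma$.

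The integral over $p$ of a regular function is Hölder continuous in $K$, and its lattice sums converge at a rate $L^{-c}$. To see this, note that all quantities are $O(h)$ when $|K|\le h$. For larger $|K|$, remove balls of radius $h$ around $p=0,\pm K$, use the gradient bound, and optimize in $h$.

By (14), $s_2$ is regular with constants $O(d^{-2})$. Hence
$$|\sigma_2^L+\sigma_{\rm res}-\sigma|\preceq\rho^{-c}.\tag{18}$$

Finally, evaluate (17) with a small fixed $d$. In bipolar coordinates, $c_K(s)$ is Lipschitz in $|K|$ with constant $C(1+s)$. Interpolating with Lemma 8(b) shows that $\sigma$ is Hölder continuous on $[0,k_1]$.

## 7. The decay cascade

Let $\alpha>0$ be a small constant, chosen below. Extend $\sigma$ from $[0,k_1]$ by constants and mollify at scale $\rho^{-\alpha}$. The result $\sigma^\flat$ is bounded, has $j$-th derivative $O(\rho^{j\alpha})$, and satisfies $|\sigma^\flat-\sigma|\le C\rho^{-c\alpha}$ on $[0,k_1]$.

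On $\{\mathcal N\le D\}$ define an evolution in which phonons only split:
$$\epsilon_p=e_p+\mu^2\sigma^\flat(|p|),\qquad H_{\rm s}=d\Gamma(\epsilon)+\mu\mathbf 1_{\mathcal N\le D}B_+,\qquad\mathcal U(t)=e^{-itH_{\rm s}}.$$
Put $\varphi_0=\Omega^{-1/2}a_k^*|0\rangle$ and $\varphi_t=\mathcal U(t)\varphi_0$. The one-particle component of $\varphi_t$ is exactly $e^{-it\epsilon_k}\varphi_0$.

Each splitting changes $H_0$ by at most $d$. All vectors below therefore have energy at most $e_k+o(1)<e(k_1)$.

**Lemma 9.** *If $F$ has energy at most $e_k+2Dd$ and $0\le t\le\tau\rho$, then $\|\mathcal U(t)F\|\preceq\|F\|$. Moreover,*
$$\|\mathbf 1_{\mathcal N=D}\varphi_t\|=O(\rho^{-\infty}),\qquad\|(H_0-e_k)\varphi_t\|\preceq\mu .$$

*Proof.* We first show that, for $t\le L$ and vectors $f(s)$ of energy at most $e(k_1)$,
$$\Big\|\int_0^te^{isH_0}B_+f(s)\,ds\Big\|^2\le C\int_0^t\|f(s)\|^2ds,\tag{19}$$
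with $C$ independent of the particle number.

Pair the integral with a vector $\psi$, which we may take to have energy at most $e(k_*)$. Apply Cauchy–Schwarz in $(s,K)$. One factor is controlled by $\int_Ke_K\|a_Kf\|^2\le C\|f\|^2$.

For the other factor, majorize $\mathbf 1_{[0,t]}$ by a function whose Fourier transform is $O(t)$ and supported in $[-1/t,1/t]$. With $q=K-p$, Schur's test, (15) and (14) give
$$\int_K\int_0^t\Big\|\int_p\frac{\beta}{\sqrt{e_K}}\,e^{-is(e_p+e_q)}a_pa_q\psi\Big\|^2ds\le C\int_{p,q}e_pe_q\|a_pa_q\psi\|^2\le C\|H_0\psi\|^2 .$$
This proves (19).

Conjugation by $\lambda^{\mathcal N}$ replaces $B_+$ by $\lambda B_+$. Let $1\le\lambda\le\sqrt D$, and use Duhamel's formula, (19), and $\|d\Gamma(\sigma^\flat)\|\le CD$. They show that $\|\lambda^{\mathcal N}\mathcal U(t)F\|$ at most doubles over a time $c\rho/D$. Hence
$$\|\lambda^{\mathcal N}\mathcal U(t)F\|\le C^D\|\lambda^{\mathcal N}F\|\qquad(t\le\tau\rho).$$
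The choices $\lambda=1$ and $\lambda=\sqrt D$ give the first two claims. The third follows from $(H_{\rm s}-\epsilon_k)\varphi_t=\mu\,\mathcal U(t)B_+\varphi_0$. ∎

The next lemma shows that, along this evolution, merging only produces the self-energy.

**Lemma 10.** *For $0\le t\le\tau\rho$,*
$$\big\|\big(B_--\mu\,d\Gamma(\sigma_{\rm res})\big)\varphi_t\big\|\preceq\rho^{C\alpha}\mu\big(\mu^{1/6}+(1+t)^{-1/3}\big).$$

*Proof.* The commutation relations give
$$[a_pa_q,B_+]=2\beta(p,q)a_{p+q}+2\int_r\beta(p,r)a_r^*a_{p+r}a_q+2\int_r\beta(q,r)a_r^*a_{q+r}a_p .$$
Put $q=K-p$. Since $a_pa_q\varphi_0=0$, Duhamel's formula yields
$$\int_p\beta\,a_pa_q\varphi_t=-2i\mu\,\mathbf 1_{\mathcal N\le D-2}\int_0^t\mathcal U(s)\Big(c_K^L(s)e^{-is\epsilon_K}a_K+2E_K(s)\Big)\varphi_{t-s}\,ds,\tag{20}$$
where
$$c^L_K(s)=\int_p\beta^2e^{-is(\epsilon_p+\epsilon_q-\epsilon_K)},\qquad E_K(s)=\int_{p,r}\beta(p,q)\beta(p,r)e^{-is(\epsilon_p+\epsilon_q)}a_r^*a_{p+r}a_q .$$
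We obtain $B_-\varphi_t$ by applying $\int_Ka_K^*$ to (20). This map has norm at most $\sqrt D$ on square-integrable families of vectors. It therefore suffices to estimate (20) in $L^2(\int_K)$.

*The exchange term.* Up to powers of $D$, the term $E_K(s)$ is controlled by the two-particle operator
$$(\mathcal X_sf)(K,r)=\int_p\beta(p,K-p)\beta(p,r)e^{-is(\epsilon_p+\epsilon_{K-p})}f(r+p,K-p),$$
with the other particles as spectators. We bound it in two ways.

First, insert smooth momentum cutoffs and use (1) and Fourier inversion of $\chi$. This writes $\beta(p,q)$ as a superposition, of total weight $\preceq1$, of products $a(p)b_1(q)b_2(p+q)$. Here $a$ is as in Lemma 8(a), and $|b_i|\le1$.

Apart from bounded multipliers on the input and output, $\mathcal X_s$ is then a superposition of maps
$$f\mapsto\int_pa(p)e^{-is\epsilon_p}f(r+p,K-p).$$
In position space each such map is multiplication by the kernel in Lemma 8(a). The factor $e^{-is\mu^2\sigma^\flat}$ costs $\rho^{C\alpha}$ in the symbol bounds. Thus $\|\mathcal X_s\|\preceq\rho^{C\alpha}(1+s)^{-3/2}$.

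Second, apply Cauchy–Schwarz in $p$ with the weight $\mu^2+(H_0-e_k)^2$. By (15), the inverse weight has integral $O(1/\mu)$, uniformly in the spectator momenta. Lemma 9 then gives $\|\mathcal X_s\varphi_{t-s}\|\preceq\mu^{1/2}$.

So the exchange term contributes to (20) at most
$$\preceq\rho^{C\alpha}\mu\int_0^\infty\min\{(1+s)^{-3/2},\mu^{1/2}\}\,ds\preceq\rho^{C\alpha}\mu^{7/6}.$$

*The direct term.* In $c_K^L$, smoothly remove the balls of radius $1/\rho$ around $p=0$ and $p=K$, at a cost $O(\rho^{-3})$. The remaining summand has $j$-th derivatives $O(\rho^j)$. Since $L\ge\rho^{1+\varepsilon}$, Poisson summation replaces the sum by the integral up to $O(\rho^{-\infty})$.

By Lemma 8(b), for $s\le\tau\rho$,
$$|c_K^L(s)|+|c_K(s)|\preceq\rho^{C\alpha}(1+s)^{-4/3},\qquad|c_K^L(s)-c_K(s)|\le C(\mu^2s+\rho^{-3}).$$
Together with (16), these bounds give
$$\Big|-2i\int_0^tc_K^L(s)\,ds-\sigma_{\rm res}(K)\Big|\preceq\rho^{C\alpha}\big(\mu^{2/7}+(1+t)^{-1/3}\big).$$

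Next, $[a_K,B_+]=2\int_r\beta(K,r)a_r^*a_{K+r}$. Duhamel's formula and Lemma 9 therefore give
$$\big\|\mathbf 1_{\mathcal N\le D-2}\big(e^{-is\epsilon_K}\mathcal U(s)a_K\varphi_{t-s}-a_K\varphi_t\big)\big\|_{L^2(\int_K)}\preceq\min(1,\mu s).$$
Integrated against $|c_K^L(s)|$, this error is $\preceq\rho^{C\alpha}\mu^{1/3}$.

The direct term thus equals $\mu\,\sigma_{\rm res}(K)a_K\varphi_t$ within the claimed error. The omitted top sector is negligible by Lemma 9. ∎

### Proof of Theorem 1

We have
$$(i\partial_t-H_{\rm eff})\varphi_t=\mu^2d\Gamma(\sigma^\flat-\sigma_2^L-\sigma_{\rm res})\varphi_t-\mu\big(B_--\mu\,d\Gamma(\sigma_{\rm res})\big)\varphi_t-\mu B_+\mathbf 1_{\mathcal N=D}\varphi_t .$$
Fix $\alpha$ small. By (18) and Lemmas 9 and 10, the norm of the right side has integral $O(\rho^{-c})$ over $[0,\tau\rho]$.

By Proposition 7 and (13), the same holds for $(i\partial_t-\mathcal L)J\mathcal T\varphi_t$. Since $e^{-it\mathcal L}$ is unitary and $\|\mathcal T-1\|\preceq\mu$, there is $c_0>0$ with
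$$\sup_{t\le\tau\rho}\big\|e^{-it\mathcal L}J\varphi_0-J\varphi_t\big\|_{L^2(\mathbb P)}=O(\rho^{-c_0}).\tag{21}$$

By Proposition 5, $(J\varphi_0)\Psi=\psi_k+O(\mu\Theta)$. The inner product of $J\varphi_0$ with the image of an $n$-particle vector consists of a single cumulant block. By (12), the sectors $n\ge2$ contribute $\preceq\mu$. Hence
$$\langle J\varphi_0,J\varphi_t\rangle=e^{-it\epsilon_k}+O(\mu\rho^{o(1)}).$$
Replacing $\sigma^\flat$ by $\sigma$ costs $O(\rho^{-c\alpha})$. With (21), this proves the decay law. All estimates are uniform in $0<|k|\le k_0$.

It remains to evaluate $\gamma$. Let $p,q,k$ now denote lengths, and let $c_s=\sqrt{2\hat v(0)}$. By strict convexity, for each $p\in(0,k)$ the solution $q$ of $e(p)+e(q)=e(k)$ satisfies $k-p<q<k$. Bipolar coordinates give
$$\gamma(k)=\frac1{2\pi k}\int_0^k\frac{pq\,V^2}{e'(q)}\,dp .$$
As $p\to0$ on this curve, the numerator of (1), divided by $p$, tends to
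$$\frac{2kS_kc_s}{e'(k)}+\frac{k^2(1-S_k^2)}{c_s}>0 .$$
So $\gamma(k)>0$.

As $k\to0$ we have $q=k-p+O(k^3)$ and $S_r=(r/c_s)(1+O(r^2))$. The numerator of (1) is then $3pqk/c_s+O(k^5)$. Therefore
$$\gamma(k)=\frac9{32\pi}\int_0^kp^2(k-p)^2\,dp+O(k^7)=\frac{3k^5}{320\pi}+O(k^7).\qquad∎$$
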